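\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}{Lemma}
\numberwithin{equation}{section}

\def\sumstar{\mathop{\sum\nolimits^{\ast}}}
\newcommand{\lle}{\preccurlyeq}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\ma}{\mathrm{a}}
\newcommand{\mn}{\mathrm{n}}
\newcommand{\mw}{\mathrm{w}}
\newcommand{\dx}{\,d^{\times}}
\newcommand{\sm}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title{The error term in the second moment of twisted modular $L$-functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For fixed holomorphic or Maa{\ss} cusp forms $f_1,f_2$ of level one we evaluate
\[ \sumstar_{\chi \bmod q} L(1/2,f_1\otimes\chi)\overline{L(1/2,f_2\otimes\chi)} \]
with an error $O(q^{1-1/16+\varepsilon})$, unconditionally and for every admissible modulus. The best saving in the literature for general moduli is $q^{-1/90}$. There are two new inputs. One is a bound for bilinear forms with Kloosterman sums that rests on a fourth moment inequality for ${\rm SL}_2(\Z/q\Z)$. The other is a treatment of the shifted convolution problem which, in the critical range, is as strong as what the Ramanujan conjecture gives.
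\end{abstract}

\maketitle

\section{Introduction}

\subsection{The main result}
The twists of a cusp form by the primitive characters modulo $q$ form a family with about $q$ members, and the product of two twisted $L$-functions has conductor $q^4$. Mean values with these proportions are at the limit of present methods. The analogous problem in the $t$-aspect was solved by Good \cite{Go} through spectral theory. At the central point spectral theory falls just short, and an arithmetic argument has to be added. Young \cite{Y} found one for Eisenstein series, that is, for the fourth moment of Dirichlet $L$-functions.

For cusp forms the first power saving is due to Blomer and Mili\'cevi\'c \cite{BM}. Their theorem requires $q$ to have a suitable divisor and, for Maa{\ss} forms, the Ramanujan conjecture; in its original version it saves $q^{-1/66}$ for the most favourable moduli. Prime moduli were treated in \cite{BFKMM} and \cite{KMS}, with saving $q^{-1/144}$. All moduli were reached independently by Pascadi \cite{Pa} ($q^{-1/674}$, holomorphic forms) and by Mili\'cevi\'c, Qin and Wu \cite{MQW} ($q^{-1/216}$). Blomer and Pascadi \cite{BP} recently improved this to $q^{-1/90}$.

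Let $\psi(q)$ be the number of primitive characters modulo $q$.

\begin{theorem}\label{main}
Let $f_1,f_2$ be fixed cuspidal Hecke eigenforms for ${\rm SL}_2(\Z)$ with Hecke eigenvalues $\lambda_1(n),\lambda_2(n)$. Assume that both are holomorphic with weights congruent modulo $4$, or that both are Maa{\ss} forms of the same parity. Let $q\not\equiv 2\pmod 4$ and
\[ Q(s)=\prod_{p\mid q}\Bigl(\sum_{k\ge0}\lambda_1(p^k)\lambda_2(p^k)p^{-ks}\Bigr)^{-1}. \]
Then
\[ \sumstar_{\chi \bmod q} L(1/2,f_1\otimes\chi)\overline{L(1/2,f_2\otimes\chi)}=\frac{2}{\zeta(2)}\psi(q)M(f_1,f_2,q)+O_{f_1,f_2,\varepsilon}\bigl(q^{1-\frac1{16}+\varepsilon}\bigr), \]
where, with a constant $c$ depending only on $f_1$,
\[ M(f_1,f_2,q)=\begin{cases} Q(1)L(1,{\rm sym}^2f_1)\bigl(\log q+c+Q'(1)/Q(1)\bigr), & f_1=f_2,\\ Q(1)L(1,f_1\times f_2), & f_1\ne f_2.\end{cases} \]
\end{theorem}

For $f_1=f_2$ our $Q(s)$ is the product $P(s)$ of \cite{BM} multiplied by $\prod_{p\mid q}(1-p^{-s})$. These Euler factors of $\zeta(s)$ appear to have been left out there, so we derive the main term afresh.

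The conjectures of \cite{CFKRS} predict the error term $O(q^{1/2+\varepsilon})$. We do not reach this, and the exponent $1/16$ is the limit of the estimates proved here.

\subsection{The methods}
We give an informal sketch. One has to bound sums of $\lambda_1(m)\lambda_2(n)(mn)^{-1/2}$ over $m\equiv\pm n\pmod q$, which we sort by the size $\tau^2$ of $n/m$. Their spectral expansion has the shape
\[ q^{-1/2}\sum_{|t_\pi|\le\tau}\lambda_\pi(q)L(1/2,\pi)c_\pi,\qquad \sum_\pi|c_\pi|^2\ll1, \]
with triple product periods $c_\pi$. The Ramanujan conjecture gives the bound $\tau q^{-1/2}$. H\"older's inequality, as used in \cite{BM}, gives only the square root of this. We keep the central values intact and use their non-negativity to estimate the sum by
\[ q^{-1/2}\Bigl(\sum_\pi\lambda_\pi(q)^2L(1/2,\pi)\Bigr)^{1/2}\Bigl(\sum_\pi L(1/2,\pi)|c_\pi|^2\Bigr)^{1/2}. \]

The first moment here is treated in Section \ref{sec:first} by the Kuznetsov formula and van der Corput's method. The second is a cuspidal relative of the fifth moments studied in \cite{KY,BK,Kh}. Regrouping a product of four automorphic forms, as in \cite{BR}, leads to a dual spectrum that may contain exceptional eigenvalues. In Section \ref{sec:triple} we remove their effect by a recursion modelled on that of Deshouillers and Iwaniec \cite[Theorem 6]{DI}. Altogether we save $q^{-1/16}$ for $\tau^2\le q^{7/8}$. Following Blomer and Harcos \cite{BH1}, we work with vectors in the Kirillov model, so that holomorphic and Maa{\ss} forms are handled together.

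\subsection{Bilinear forms with Kloosterman sums}
For $\tau^2\ge q^{7/8}$, Voronoi summation produces a bilinear form with lengths satisfying $MN\le q^{9/8}$. The next theorem covers this range.

\begin{theorem}\label{bilinear}
Let $V_1,V_2$ be smooth functions supported in $[1/4,1]$ with bounded derivatives. For all $q\in\mathbb N$, $(a,q)=1$ and $M,N\ge1$ we have
\[ \sum_{m,n}\lambda_1(m)\lambda_2(n)V_1\Bigl(\frac mM\Bigr)V_2\Bigl(\frac nN\Bigr)S(am,n;q)\ll (qMN)^\varepsilon\bigl(MNq^{3/8}+(MN)^{1/2}q^{15/16}\bigr). \]
\end{theorem}

At $MN=q^{9/8}$ this improves on Weil's bound by $q^{-1/8}$. As in the work of Shkredov \cite{Sh} and Pascadi \cite{Pa}, we regard the Kloosterman matrix as an average of M\"obius transformations acting on $\mathbb P^1(\Z/q\Z)$. If the bilinear form is large, then so are the matrix coefficients at many words of length three. We count the large matrix coefficients by a fourth moment inequality (Lemma \ref{fourth}) and a multiplicative energy bound (Lemma \ref{energy}). The latter needs $m$ to have at most two prime factors. We reduce to this case by factoring $m$ and regrouping the variables, as is done for the divisor function in \cite{BFKMM}.

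\medskip
\textbf{Notation.} We write $A\lle B$ if $A\ll_\varepsilon\mathcal Q^\varepsilon B$ for every $\varepsilon>0$, where $\mathcal Q$ is the product of the large parameters present. A term is negligible if it is $O(\mathcal Q^{-A})$ with $A$ as large as we wish. Implied constants may depend on $f_1,f_2$, and $d^\times y=dy/|y|$.

\section{Automorphic preliminaries}

\subsection{Smooth vectors}
Let $G={\rm PGL}_2(\R)$ and $\Gamma={\rm GL}_2(\Z)$, and let $\Gamma_0(\ell)\subseteq\Gamma$ consist of the matrices whose lower left entry is divisible by $\ell$. Put
\[ \mn(x)=\sm1x01,\qquad \bar\mn(x)=\sm10x1,\qquad \ma(y)=\sm y001,\qquad \mw=\sm01{-1}0 . \]
Let $X,Y,H$ be the generators of $\mn(x),\bar\mn(x),\ma(e^x)$, and let $\Omega=H^2-H+XY$. We write $(gF)(x)=F(xg)$ and $F^\gamma(x)=F(\gamma x)$. Inner products on congruence quotients of $G$ refer to the invariant probability measure. They do not depend on the congruence subgroup and are preserved by $F\mapsto F^\gamma$ for $\gamma\in{\rm GL}_2(\mathbb Q)$.

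For the following facts see \cite[Section 2]{BH1}. Let $\mathcal V_j$ be the space of smooth vectors in the representation on $\Gamma\backslash G$ generated by $f_j$. Each $F\in\mathcal V_j$ is bounded and rapidly decreasing in the cusp, as are its derivatives, and
\[ F(\mn(x)\ma(y))=\sum_{n\ne0}\frac{\lambda_j(|n|)}{\sqrt{|n|}}W_F(ny)e(nx), \]
\begin{equation}\label{Wdecay}
(y\partial_y)^kW_F(y)\ll |y|^{1/2-\varepsilon}(1+|y|)^{-A}.
\end{equation}
Every function in $C_c^\infty(\R^\times)$ occurs as $W_F$. We have $W_{\mn(x)\ma(u)F}(y)=e(xy)W_F(uy)$. The Lie algebra acts on $W_F$ by differential operators, and $X$ acts as multiplication by $2\pi iy$.

Let $\mathcal V^c$ be the set of $F\in\mathcal V_1\cup\mathcal V_2$ with $W_F\in C_c^\infty(\R^\times)$. It is stable under complex conjugation, upper triangular matrices, $X$, $X^{-1}$, $Y$ and $H$. In estimates involving such vectors, the implied constant depends on a compact set containing the support of $W_F$, and polynomially on the sup norms of finitely many derivatives of $W_F$. The number of derivatives may depend on $\varepsilon$.

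For $(b,c)=1$, invariance under $\Gamma$ gives the Voronoi formula
\begin{equation}\label{voronoi}
F(\mn(b/c)\ma(y))=(\mw F)\bigl(\mn(-\bar b/c)\ma(1/(c^2y))\bigr),
\end{equation}
and hence
\begin{equation}\label{logbound}
\int_0^\infty|F(\mn(b/c)\ma(y))|\dx y\ll\log 2c.
\end{equation}
By \cite{KS}, the Hecke eigenvalues of every cuspidal representation satisfy $|\lambda(p)|\le2p^{7/64}$, so that $\lambda(n)\ll n^{1/9}$. By \cite{GJ} and Rankin--Selberg theory,
\begin{equation}\label{l4}
\sum_{n\le x}|\lambda_j(n)|^4\lle x.
\end{equation}

\subsection{Spectral decomposition}
We quote from \cite[Section 2]{BH2}; for the oldforms see also \cite[Lemma 2]{BM}. The complement of the constants in $L^2(\Gamma_0(\ell)\backslash G)$ is a direct integral over automorphic representations $\varpi$ of conductor $\ell_\varpi\mid\ell$. The operator $\Omega$ acts on $\varpi$ by $-1/4-t_\varpi^2$, and for $(r,\ell)=1$ the Hecke operator
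\[ T_r\Phi=r^{-1/2}\sum_{ee'=r}\ \sum_{b\bmod e'}\Phi^{\sm eb0{e'}} \]
acts by $\lambda_\varpi(r)$. We reserve the letter $\pi$ for cuspidal $\varpi$. The Eisenstein eigenvalues are $\sum_{ab=r}\chi(a)\bar\chi(b)(a/b)^{it}$, where the square of the conductor of $\chi$ divides $\ell$. For $\tau\ge1$ the set $|t_\varpi|\le\tau$ has spectral measure $\lle\ell\tau^2$, and its Eisenstein part has measure $\ll\ell^{1/2}\tau$.

Let $\Phi$ be smooth with bounded derivatives, and put $\widehat\Phi(h,y)=\int_0^1\Phi(\mn(x)\ma(y))e(-hx)\,dx$. For $h\ne0$ we have
\begin{equation}\label{spectral}
\widehat\Phi(h,y)=\int\sum_{g\mid\ell/\ell_\varpi}\frac{\lambda^{(g)}_\varpi(|h|)}{\sqrt{|h|}}W_{\varpi,g}(hy)\,d\varpi,\qquad \sum_g\int|W_{\varpi,g}(u)|^2\dx u\lle\|\Phi_\varpi\|^2 .
\end{equation}
Here $\lambda^{(g)}_\varpi(h)\ll g^\varepsilon(g,h)h^{1/9}$, with $h^\varepsilon$ in place of $h^{1/9}$ in the Eisenstein case. Replacing $\Phi$ by $X\Phi$ multiplies $W_{\varpi,g}(u)$ by $2\pi iu$. In the cuspidal case
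\[ \Phi_\pi=\sum_g\sum_{e\mid g}\xi_g(e)\varphi_g^{\ma(e)},\qquad \xi_g(e)\ll g^\varepsilon, \]
where $\varphi_g$ is the vector of level $\ell_\pi$ with Kirillov function $W_{\pi,g}$. By Guo \cite{Gu} we have $L(1/2,\pi)\ge0$. Thus Hecke's integral $\mathcal L(\Phi)=\int_0^\infty\Phi(\ma(y))\dx y$ satisfies
\begin{equation}\label{hecke}
\mathcal L(\Phi_\pi)\lle L(1/2,\pi)\sum_g\int|W_{\pi,g}(u)|\dx u .
\end{equation}
We write $L^{(\ell)}$ for an $L$-function without its Euler factors at $p\mid\ell$. At $s=1/2$ these factors are positive, and their product is $\ell^{o(1)}$.

\begin{lemma}\label{crude}
Let $\tau\ge1$ and $0<y_0\le1$, and suppose that $\|\Omega^iX^j\Phi\|\ll_{i,j}\tau^{2i+j}$. Then
\[ \int_{y_0}^\infty\sum_{h\ne0,\ d\mid h}|\widehat\Phi(h,y)|\dx y\lle\frac{\ell^{3/2}\tau}{d}\Bigl(\frac{\tau}{y_0}\Bigr)^{11/18}. \]
If $(d,\ell)=1$ and $\Psi$ is the Eisenstein part of $T_d\Phi$, then
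\[ \int_{y_0}^\infty\sum_{h\ne0}|\widehat\Psi(h,y)|\dx y\lle\ell^{1/4}\tau y_0^{-1/2}. \]
\end{lemma}

\begin{proof}
Plancherel's formula for the functions $\Omega^iX^j\Phi$ gives
\[ \int\sum_g\int|W_{\varpi,g}(u)|^2(1+|t_\varpi|/\tau)^4(1+|u|/\tau)^2\dx u\,d\varpi\lle1. \]
For fixed $0<\sigma<1$, the Cauchy--Schwarz inequality therefore bounds the corresponding integral of $|W_{\varpi,g}(u)||u/\tau|^\sigma$ by $\ell^{1/2}\tau$, and its Eisenstein part by $\ell^{1/4}\tau^{1/2}$. Now insert \eqref{spectral} and put $u=hy$. The sum over $|h|\le|u|/y_0$ contributes $\ell d^{-1}(|u|/y_0)^{11/18}$ in the first case and $(|u|/y_0)^{1/2+\varepsilon}$ in the second.
\end{proof}

\section{The core argument}

\subsection{The main term}
Fix a real smooth function $W$ supported in $[1/4,1]$ whose Mellin transform satisfies $\widetilde W(0)=1$. Let $F_j\in\mathcal V_j$ have $W_{F_j}=W$. For $F\in\mathcal V_j$ and $\chi$ primitive modulo $q$, put
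\[ \Theta(F,\chi,y)=\sum_{n\ne0}\frac{\lambda_j(|n|)\chi(n)}{\sqrt{|n|}}W_F(ny). \]
By \eqref{voronoi} we have $\Theta(F,\chi,y)=\epsilon_\chi\Theta(\mw F,\bar\chi,1/(q^2y))$, where $\epsilon_\chi$ is the square of the normalized Gau{\ss} sum. Moreover $\int_0^\infty\Theta(F_j,\chi,y)\dx y=L(1/2,f_j\otimes\chi)$. The moment in Theorem \ref{main} therefore equals
\begin{equation}\label{start}
2\int_0^\infty\!\!\int_0^\infty\sumstar_{\chi\bmod q}\Theta(F_1,\chi,\tau y)\overline{\Theta(F_2,\chi,y/\tau)}\dx y\dx\tau .
\end{equation}
Let $\mu_j(n)$ be the coefficients of $1/L(s,f_j)$. By orthogonality of characters and M\"obius inversion, the integrand is
\begin{equation}\label{expand}
\sum_{d\mid q}\phi(d)\mu\Bigl(\frac qd\Bigr)\sum_{\ell_1,\ell_2\mid q^\infty}\frac{\mu_1(\ell_1)\mu_2(\ell_2)}{\sqrt{\ell_1\ell_2}}\sum_{d\mid h}\widehat\Phi(h,y),
\end{equation}
where
\begin{equation}\label{Phi}
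\Phi=(\ma(\tau)F_1)^{\ma(\ell_1)}\cdot(\ma(1/\tau)\overline{F_2})^{\ma(\ell_2)}.
\end{equation}
Only cubefree $\ell_1,\ell_2$ occur, so there are $\lle 1$ triples $(d,\ell_1,\ell_2)$.

Consider first the range $q^{-1/16}\le\tau\le q^{1/16}$. The functional equation turns the part $y\le1/q$ into the part $y\ge1/q$, with $\mw F_j$ in place of $F_j$. In both parts we estimate the terms $h\ne0$ as follows. Put $\ell=\ell_1\ell_2$. If $\ell\ge q^{1/6}$, we bound the $h$-sum by $2\sup_x|\Phi(\mn(x)\ma(y))|$ and get a contribution $\lle q\ell^{-7/18}\le q^{15/16}$. If $\ell<q^{1/6}$, Lemma \ref{crude} gives a contribution
\[ \lle\ell^{10/9}q^{1/16}(q^{17/16})^{11/18}\le q^{9/10}. \]

The terms $h=0$ recombine to the diagonal. By \eqref{Wdecay} we may extend their integral to all $\tau>0$ with an error $\lle q^{15/16}$. Write the functional equation as
\[ L(1/2-s,f_j\otimes\chi)=\epsilon_\chi q^{2s}\gamma_j^\pm(s)L(1/2+s,f_j\otimes\bar\chi),\qquad \chi(-1)=\pm1. \]
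Comparison with the functional equation of $\Theta$ shows that $W_{\mw F_j}(y)\pm W_{\mw F_j}(-y)$ has Mellin transform $\gamma_j^\pm(s)\widetilde W(-s)$. So the diagonal is
\[ \frac{\psi(q)}{2\pi i}\int_{(1)}\frac{Q(1+2s)L(1+2s,f_1\times f_2)}{\zeta(2+4s)}\bigl(\widetilde W(s)^2+\gamma(s)\widetilde W(-s)^2\bigr)q^{2s}\frac{ds}s, \]
where $\gamma=\frac12(\gamma_1^+\gamma_2^++\gamma_1^-\gamma_2^-)$. Our hypothesis on $f_1,f_2$ gives $\gamma(0)=1$, so the bracket is $2+\gamma'(0)s+O(s^2)$. Moving the contour to $\Re s=-1/4+\varepsilon$, we obtain the main term of Theorem \ref{main} and an error $\lle q^{1/2}$.

\subsection{The off-diagonal term}
By symmetry it remains to treat $\tau\ge q^{1/16}$. With $\Phi$ as in \eqref{Phi}, put
\[ \mathcal R(d,\ell_1,\ell_2)=\int_{q^{1/16}}^\infty\int_0^\infty\frac1d\sum_{b\bmod d}\Phi(\mn(b/d)\ma(y))\dx y\dx\tau . \]
Suppose for now that $(\ell_1,\ell_2)=1$ and that $\ell=\ell_1\ell_2$ is cubefree. Let $\ell_0$ be the squarefree kernel of $\ell$, and let
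\[ B(\ell)=\ell^{11/16}\ell_0^{1/2}\ge\ell^{15/16}. \]
For $F,F'\in\mathcal V^c$ define
\begin{equation}\label{class}
\Phi_\tau[F,F']=(\ma(\tau)\mw F)^{\ma(\ell_1)}\cdot(\ma(1/\tau)F')^{\ma(\ell_2)}.
\end{equation}
The following result is proved in Sections \ref{sec:first}--\ref{sec:prop}.

\begin{prop}\label{period}
Let $(d,\ell)=1$, $d\le D$, $\ell\le D^{1/15}$ and $1\le\tau^2\le D^{7/8}\ell^{-5/8}$. Then
\[ \mathcal L(T_d\Phi_\tau[F,F'])\lle B(\ell)D^{7/16}+D^{1/2}\tau^{-2}. \]
\end{prop}

By \eqref{logbound}, the left side is trivially $\ll d^{1/2+\varepsilon}$ for every $\tau>0$.

\begin{lemma}\label{Rbound}
If $d\mid q$, the numbers $d,\ell_1,\ell_2$ are pairwise coprime and $\ell$ is cubefree, then $\mathcal R(d,\ell_1,\ell_2)\lle B(\ell)d^{-1/16}$.
\end{lemma}

\begin{proof}
By \eqref{logbound} we have $\mathcal R\lle1$, so we may assume that $\ell\le d^{1/15}$.

Let $\tau^2\ge d^{7/8}\ell^{-5/8}$. Write $b/d$ in lowest terms and apply \eqref{voronoi} to $F_2$. The integrand becomes
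\[ \frac1d\sum_{c\mid d}\sum_{m\ge1}\sum_{n\ne0}\frac{\lambda_1(m)\lambda_2(|n|)}{\sqrt{m|n|}}W\Bigl(\frac mM\Bigr)\overline{W_{\mw F_2}\Bigl(\frac nN\Bigr)}S(\ell_1\bar\ell_2m,n;c), \]
with $M=1/(\ell_1\tau y)$ and $N=c^2\ell_2y/\tau$, so that $MN\le d^2\ell/\tau^2$. By \eqref{Wdecay}, a dyadic partition and Theorem \ref{bilinear}, this is
\[ \lle d^{-1/16}+d^{3/8}\ell^{1/2}/\tau\ll\ell^{13/16}d^{-1/16}. \]
Each term vanishes for $M<1$ and decays rapidly as $N\to0$. Hence the integration costs only a power of $\log q$.

Let now $\tau^2\le d^{7/8}\ell^{-5/8}$. By M\"obius inversion the $y$-integral equals
\begin{equation}\label{toHecke}
\frac1d\sum_{c\mid d}\mu(d/c)\sqrt c\,\mathcal L(T_c\Phi).
\end{equation}
A dyadic partition of $W_{\mw F_1}$ gives $\mw F_1=\sum_Kc_K\,\ma(K)U_K$. Here $K$ runs over $2^\Z$, the vectors $U_K\in\mathcal V^c$ satisfy uniform bounds, and $c_K\ll\min(K^{-1/2+\varepsilon},K^A)$. Thus
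\[ \Phi=\sum_Kc_K\,\ma(K^{-1/2})\Phi_{\tau/\sqrt K}[U_K,\overline{F_2}], \]
and $\mathcal L\circ T_c$ is unchanged by $\ma(K^{-1/2})$. For $q^{-\varepsilon}\le K\le\tau^2$ we use Proposition \ref{period} with $D=dq^{2\varepsilon}$, and for the other $K$ we use the trivial bound. This shows that \eqref{toHecke} is $\lle B(\ell)d^{-1/16}+1/\tau$. Since $1/\tau\le q^{-1/16}\le d^{-1/16}$, the lemma follows.
\end{proof}

\subsection{Completion of the proof}
We remove the coprimality conditions. The integrand of $\mathcal R$ is a sum over $\ell_1m\equiv\ell_2n\pmod d$. If $p\mid(\ell_1,\ell_2)$, rescaling $y$ gives
\[ \mathcal R(d,\ell_1,\ell_2)=\mathcal R\bigl(d/(d,p),\ell_1/p,\ell_2/p\bigr). \]
If $p\mid(d,\ell_1)$ and $p\nmid\ell_2$, then $p\mid n$, and the Hecke relation gives
\[ \mathcal R(d,\ell_1,\ell_2)=\frac{\lambda_2(p)}{\sqrt p}\mathcal R(d/p,\ell_1/p,\ell_2)-\frac1p\mathcal R(d/p,\ell_1/p,p\ell_2). \]
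The same holds with the indices interchanged.

Put $u=p^{1/16}$, so that $|\lambda_i(p)|p^{-1/2}\le2u^{-6}$. Let $j,a,b$ be the $p$-adic valuations of $d,\ell_1,\ell_2$. For cubefree $\ell_1,\ell_2$, these relations and Lemma \ref{Rbound} give
\[ \mathcal R(d,\ell_1,\ell_2)\lle d^{-1/16}\prod_{p\mid q}\varrho(j,a,b), \]
where $\varrho$ is symmetric in $a,b$ and is defined by
\begin{gather*}
\varrho(j,0,0)=1,\qquad\varrho(0,1,0)=u^{19},\qquad\varrho(0,2,0)=u^{30},\\
\varrho(j,a,b)=u\,\varrho(\max(j-1,0),a-1,b-1)\qquad(a,b\ge1),\\
\varrho(j,a,0)=2u^{-5}\varrho(j-1,a-1,0)+u^{-15}\varrho(j-1,a-1,1)\qquad(j,a\ge1).
\end{gather*}
Induction shows that $\varrho(j,1,0)\le5u^4$ and $\varrho(j,2,0)\ll u^{14}$ for $j\ge1$. Let $m_0=1$, $m_1=2u^{-6}$ and $m_2=u^{-16}$. By \eqref{expand}, the range $\tau\ge q^{1/16}$ contributes to \eqref{start}
\[ \lle q^{15/16}\prod_{p^k\| q}\ \sum_{j=k-1}^k\ \sum_{a,b\le2}u^{-15(k-j)}m_am_b\,\varrho(j,a,b). \]
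Since $j=0$ forces $k-j=1$, every summand is $O(1)$. The product is therefore $\lle1$. This proves Theorem \ref{main}, given Theorem \ref{bilinear} and Proposition \ref{period}.

\section{Hecke eigenvalues weighted by central values}\label{sec:first}

\begin{prop}\label{first}
Let $\ell$ be cubefree, $(d,\ell)=1$, $d\le D$ and $\ell\le D^{1/15}$. Then
\[ \sum_{\ell_\pi\mid\ell,\ |t_\pi|^2\le D^{7/8}\ell^{-5/8}}\lambda_\pi(d)^2L(1/2,\pi)\lle\ell^{3/8}D^{7/8}. \]
\end{prop}

The approximate functional equation and the spectral large sieve \cite[Theorem 2]{DI} give $\sum_{|t_\pi|\le\tau}L(1/2,\pi)\lle\ell\tau^2$. With Deligne's bound this settles the holomorphic $\pi$. With $\lambda_\pi(d)\ll D^{1/9}$ it settles the range $|t_\pi|\le D^{1/4}$. We are left with Maa{\ss} forms having $t_\pi\asymp\tau$, where $D^{1/2}\le\tau^2\le D^{7/8}\ell^{-5/8}$.

\subsection{The Kuznetsov formula}
Let $h(t)=(t/\tau)^{4J}e^{-t^2/\tau^2}$, with $J$ large in terms of $\varepsilon$. This function is non-negative on the spectrum. The geometric side of the Kuznetsov formula \cite[Theorem 16.3]{IK} is
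\[ O(\delta_{m=n}\tau^2)+\sum_{\ell\mid c}\frac{S(m,n;c)}{c}h^+\Bigl(\frac{4\pi\sqrt{mn}}c\Bigr),\qquad h^+(x)=\frac{2i}\pi\int J_{2it}(x)\frac{t\,h(t)}{\cosh\pi t}\,dt . \]
For $(mn,\ell)=1$ its spectral side is $\int h(t_\varpi)\omega_\varpi\lambda_\varpi(m)\lambda_\varpi(n)\,d\varpi$, taken over the non-holomorphic $\varpi$. The weights satisfy $0\le\ell\omega_\varpi\lle1$, and $1\lle\ell\omega_\pi$ in the cuspidal case.

The Mehler--Sonine formula gives
\begin{equation}\label{hplus}
h^+(x)=\frac2{\pi^2}\int\cos(x\cosh u)k(u)\,du,\qquad k(u)=\int t\tanh(\pi t)h(t)\cos(2tu)\,dt .
\end{equation}
We have $k(u)\ll\tau^2(1+\tau|u|)^{-4J}$, so $h^+(x)\ll\tau$. The moments of $k$ of order at most $J$ vanish. Expanding $\cos(x\cosh u)$ to order $J$ at $u=0$, we see that $h^+(x)$ is negligible for $x\le\tau^2D^{-\varepsilon}$. A shift to $\Im t=-1$ gives $h^+(x)\ll x\tau^{O(1)}$ for $x\le1$. We may therefore restrict to $c\le D^\varepsilon\sqrt{mn}/\tau^2$.

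By Weil's bound the Kloosterman term is $\lle\ell^{-1}(m,n,\ell)^{1/2}(mn)^{1/4}$. We apply this at a level $\ell'\mid\ell$, use $\lambda_\pi(d)\lambda_\pi(r)=\sum_{k\mid(d,r)}\lambda_\pi(dr/k^2)$, and keep only the newforms by positivity. For $|a_r|\le r^{-1/2}$ we obtain
\begin{equation}\label{meanvalue}
\sum_{\ell_\pi=\ell'}h(t_\pi)\lambda_\pi(d)^2\Bigl|\sum_{r\le Z}a_r\lambda_\pi(r)\Bigr|^2\lle\ell'\tau^2+D^{1/2}Z^{3/2}.
\end{equation}

\subsection{Proof of Proposition \ref{first}}
Put $\rho=D^{1/4}\ell^{-3/4}\ge1$ and $R=\tau^2/\rho$. Let $V_0$ be smooth, equal to $1$ on $[0,1/2]$ and to $0$ on $[1,\infty)$. Write
\[ L^{(\ell)}(1/2,\pi)=A_\pi+A_\pi',\qquad A_\pi=\sum_{(r,\ell)=1}\frac{\lambda_\pi(r)}{\sqrt r}V_0\Bigl(\frac rR\Bigr). \]
By non-negativity it suffices to bound $\ell\sum_\pi h(t_\pi)\omega_\pi\lambda_\pi(d)^2(A_\pi+A'_\pi)$.

We begin with $A'_\pi$, where we may assume $|t_\pi|\le\tau D^\varepsilon$. Let $\mu_\pi$ denote the coefficients of $1/L(s,\pi)$, and put $Z_e=D^{3\varepsilon}\ell_\pi e\rho$. Up to a negligible error, the functional equation gives
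\[ A_\pi'\lle\sum_{e\mid\ell_0^2}\frac{|\mu_\pi(e)|}{\sqrt e}\int\Bigl|\sum_{r\le Z_e}\frac{\lambda_\pi(r)}{r^{1/2+\varepsilon+iv}}\Bigr|\frac{dv}{1+v^2}. \]
We have $|\lambda_\pi(p)|=p^{-1/2}$ for $p\,\|\,\ell_\pi$ and $\lambda_\pi(p)=0$ for $p^2\mid\ell_\pi$. Hence $|\mu_\pi(e)|e^{1/4}\ell_\pi^{5/4}\lle\ell^{5/4}$. By the Cauchy--Schwarz inequality and \eqref{meanvalue}, with $Z=1$ and with $Z=Z_e$, the terms $A_\pi'$ contribute
\begin{equation}\label{dualpart}
\lle\ell\tau^2+\ell^{5/4}\tau D^{1/4}\rho^{3/4}.
\end{equation}

For $A_\pi$ we write $\lambda_\pi(d)^2=\sum_{k\mid d}\lambda_\pi(k^2)$ and apply the Kuznetsov formula with $n=k^2\le D^2$. The diagonal term and the continuous spectrum contribute $\lle\ell\tau^2$ trivially. In the Kloosterman term we restrict to $r\asymp R'\le R$, so that $c\le C:=D^\varepsilon\sqrt{nR'}/\tau^2$. By \eqref{hplus} and partial summation, this part is
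\begin{equation}\label{kloos}
\ll\frac{\ell\tau}{\sqrt{R'}}\sum_{c\le C,\ \ell\mid c}\frac1c\ \sup_{I,\ 2\le\xi\le4}\Bigl|\sum_{r\in I}b_c(r)\,e\Bigl(\frac{\xi\sqrt{nr}}c\Bigr)\Bigr| .
\end{equation}
Here $I$ runs over intervals of integers $r\asymp R'$. The function $b_c(r)=S(n,r;c)1_{(r,\ell)=1}$ has period $c$ and is $\lle c^{1/2}(n,c)^{1/2}$.

We claim that the inner sum is $\lle\|b_c\|_\infty(R'C+R'\tau)^{1/2}$. This is trivial if $R'\le C$. Otherwise we shift $r$ by $cj$ for $1\le j\le J_0=\lfloor R'/C\rfloor$, which leaves $b_c$ unchanged. By the Cauchy--Schwarz inequality the square of the sum is
\[ \ll\|b_c\|_\infty^2\frac{R'}{J_0}\sum_{0\le j<J_0}\Bigl|\sum_{r,\,r+cj\in I}e\Bigl(\frac{\xi\sqrt n}c\bigl(\sqrt{r+cj}-\sqrt r\bigr)\Bigr)\Bigr| . \]
For $j\ge1$ the second derivative of the phase has size $\Delta_j=j\sqrt nR'^{-5/2}$, so the $r$-sum is $\ll R'\Delta_j^{1/2}+\Delta_j^{-1/2}$. Since $\Delta_{J_0}\asymp D^{-\varepsilon}\tau^2R'^{-2}$, the average of this over $j$ is $\lle\tau+R'/\tau\ll\tau$. The claim follows.

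Consequently \eqref{kloos} is
\[ \lle\tau C^{1/2}(C+\tau)^{1/2}\lle D\rho^{-1/2}+\tau D^{1/2}\rho^{-1/4}. \]
With our choice of $\rho$, this and \eqref{dualpart} are $\lle\ell^{3/8}D^{7/8}$. \qed

\section{Triple products on average}\label{sec:triple}

We keep the notation \eqref{class}.

\begin{prop}\label{triple}
For $\tau\ge1$ and $\Phi=\Phi_\tau[F,F']$ we have
\[ \sum_\pi L(1/2,\pi)\|\Phi_\pi\|^2\lle\ell\ell_0 . \]
\end{prop}

\subsection{Horocycle averages}
The operators $\mn(t)$ have a spectral resolution $\int e(t\xi)\,dP(\xi)$. Let $\Pi_\tau$ be the projection to $|\xi|\le1/\tau$.

\begin{lemma}\label{horo}
Let $v,v'$ be smooth functions with bounded derivatives on a congruence quotient of $G$, and let $|t|\ge1$. Then, uniformly in the quotient,
\begin{align*}
\langle\ma(t^2)\mw v,v'\rangle&=\langle\mn(t)v,v'\rangle+O(1/|t|),\\
|\langle\mn(t)v,v'\rangle|&\le\|\Pi_{|t|^{1-\varepsilon}}v\|\,\|\Pi_{|t|^{1-\varepsilon}}v'\|+O(1/|t|).
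\end{align*}
\end{lemma}

\begin{proof}
The first formula follows from $\mn(t)=\bar\mn(1/t)\ma(t^2)\mw\,\bar\mn(1/t)$. For the second, note that $\langle\mn(t)v,v'\rangle$ is the Fourier transform of the measure $\nu=\langle dP\,v,v'\rangle$. Dilating $\nu$ amounts to applying some $\ma(u)$ to both vectors. So all derivatives of $\nu$ with respect to $\xi\partial_\xi$ are measures of bounded total variation. By partial integration, a smooth dyadic piece $|\xi|\asymp\Xi$ contributes $O((|t|\Xi)^{-A})$. The piece supported in $|\xi|\le|t|^{\varepsilon-1}$ is estimated by the Cauchy--Schwarz inequality.
\end{proof}

For $F,F'\in\mathcal V^c$ put
\[ E(R,\tau)=\sum_{r\le R}\bigl\|\Pi_\tau\bigl(F^{\ma(r)}\overline{F'}\bigr)\bigr\|^2 , \]
which is non-increasing in $\tau$. Let $\mathcal H(\kappa)$ be the statement that
\[ E(R,\tau)\lle\tau^\kappa(1+R/\tau)\qquad\text{for all }R,\tau\ge1\text{ and all }F,F'\in\mathcal V^c. \]
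The statement $\mathcal H(1)$ is trivial, and we shall prove $\mathcal H(0)$.

For $\mu\in{\rm GL}_2(\mathbb Q)$ let $\eta(\mu)=\|\Pi_{\tau^{1-\varepsilon}}(F^\mu\overline{F'})\|^2+1/\tau$. This depends only on the class $\mathbb Q^\times\Gamma\mu\Gamma$. The class of $\ma(r)$ contains $\lle r(R/r)^{1/2}\le R$ integral cosets $\Gamma\mu$ with $|\det\mu|\le R$. Hence $\mathcal H(\kappa)$ implies
\begin{equation}\label{eta}
\sum_{\substack{\mu\in\Gamma\backslash M_2(\Z)\\0<|\det\mu|\le R}}\eta(\mu)\lle R\,\tau^\kappa(1+R/\tau).
\end{equation}

\subsection{Poisson summation}
The second bound in the next lemma is a form of the Godement--Jacquet functional equation \cite{GoJ}.

\begin{lemma}\label{duality}
Assume $\mathcal H(\kappa)$. Let $V$ be a fixed smooth function supported in $[1/4,1]$, let $R,\tau\ge1$, and let $\Phi=\Phi_\tau[U_1,U_2]$, $\Phi'=\Phi_\tau[U_3,U_4]$. Then
\[ \mathcal Y(R)=\sum_{(r,\ell)=1}V(r/R)\,r^{-1/2}\langle T_r\Phi,\Phi'\rangle \]
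satisfies
\[ \mathcal Y(R)\lle\tau^\kappa\Bigl(1+\frac R\tau\Bigr)\qquad\text{and}\qquad\mathcal Y(R)\lle\tau^\kappa\ell\Bigl(1+\frac{\ell\ell_0^2\tau}R\Bigr)+\frac R{\tau^2}. \]
\end{lemma}

\begin{proof}
Write $\alpha_i=\ma(\ell_i)$. For a matrix $\delta$ occurring in $T_r$ we regroup the four factors:
\[ \langle\Phi^\delta,\Phi'\rangle=\bigl\langle\ma(\tau^2)\mw\bigl(U_1^{\alpha_1\delta}\overline{U_3^{\alpha_1}}\bigr),\ \overline{U_2^{\alpha_2\delta}}U_4^{\alpha_2}\bigr\rangle . \]
By Lemma \ref{horo} this is $\ll\eta(\alpha_1\delta\alpha_1^{-1})^{1/2}\eta(\alpha_2\delta\alpha_2^{-1})^{1/2}$, each $\eta$ being formed with the relevant pair of vectors. The matrices $\alpha_i\delta\alpha_i^{-1}$ are integral and lie in distinct cosets of $\Gamma$. So the first bound follows from \eqref{eta}.

For the second bound we may assume that $\tau$ is large and that $\tau\ge(R\ell)^\varepsilon$, since trivially $\mathcal Y(R)\lle R$. Let $Z=\tau^{\varepsilon'}$. We take $\varepsilon'$ so small that all powers $Z^{O(1)}$ below are at most $\tau^\varepsilon$, including those that arise from derivatives in Lemma \ref{horo} and in $\mathcal H(\kappa)$.

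\emph{Step 1: the kernel.} Let $k$ be an even Schwartz function such that $\hat k\in C_c^\infty(\R^\times)$ equals $1$ on a sufficiently large compact set. Let $\sigma\in C_c^\infty(-1,1)$ have integral $1$ and vanishing moments of orders $1,\dots,\lceil2/\varepsilon'\rceil$. Define a Schwartz function on $M_2(\R)$ by
\[ \varphi\Bigl(\sqrt R\sm a{b/\tau}{c/\tau}d\Bigr)=\frac{2\tau^2}RV(ad)\,Z\sigma\bigl(Z\log(a/d)\bigr)k(b)k(c)\,1_{a,d>0}. \]
Let $G^1$ be the group of real matrices of determinant $\pm1$. Normalize its Haar measure so that Lebesgue measure on matrices $\sqrt r\,g$ is $r\,dr\,dg$. For a discrete set $\Lambda\subset M_2(\mathbb Q)$ that is invariant on both sides under $\Gamma_0(\ell)$, put
\[ I(\varphi,\Lambda)=\iint\sum_{\gamma\in\Lambda}\varphi(x^{-1}\gamma y)\Phi(y)\overline{\Phi'(x)}\,dy\,dx . \]
Both variables run over $\Gamma_0(\ell)\backslash G^1$, with Haar measure for $y$ and probability measure for $x$.

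The functions $\Phi,\Phi'$ decay rapidly in the cusps, with polynomial dependence on $\tau\ell$. So changing $\varphi(h)$ by $O(\tau^{-A}(1+\|h\|)^{-5})$ has a negligible effect. If $\varphi$ vanishes on singular matrices, unfolding gives
\begin{equation}\label{unfold}
I(\varphi,\Lambda)=\sum_{\substack{\delta\in\Gamma_0(\ell)\backslash\Lambda^*\\ \det\delta\ne0}}\int_{G^1}\varphi\bigl(|\det\delta|^{1/2}g\bigr)\langle(g\Phi)^\delta,\Phi'\rangle\,dg,
\end{equation}
where $*$ denotes the adjugate.

\emph{Step 2: the direct side.} Let $\Lambda_0$ be the set of integral matrices whose lower left entry is divisible by $\ell$ and whose diagonal entries are coprime to $\ell$. We truncate $\varphi$ to $|b|,|c|\le Z$. In the coordinates $b$, $c$ and $u=\log(a/d)$ we have
\[ r\,dg=\frac R{2\tau^2}\,du\,db\,dc,\qquad ad=\frac rR+\frac{bc}{\tau^2}. \]
The matrix $\sm a{b/\tau}{c/\tau}d$ acts on $\Phi$ by replacing $U_1$ and $U_2$ with
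\[ \sm d{-c}{-b/\tau^2}aU_1\qquad\text{and}\qquad\sm ab{c/\tau^2}dU_2 . \]
At a cost of $O(Z^{O(1)}\tau^{-2})$ we drop the lower left entries and replace $ad$ by $r/R$. The integrals over $c$ and $b$ then multiply the two Kirillov functions by $\hat k(y/a)$ and $\hat k(y/d)$, which equal $1$ on their supports. What remains is the integral of $\Phi_\tau[\ma(e^{-u})U_1,\ma(e^u)U_2]$ against $Z\sigma(Zu)$, and this is $\Phi+O(\tau^{-2})$ by Taylor's formula. Thus \eqref{unfold} gives
\[ \mathcal Y(R)-I(\varphi,\Lambda_0)\lle R/\tau^2 . \]

\emph{Step 3: the dual side.} By M\"obius inversion it suffices to treat, for $e_1,e_2\mid\ell_0$, the first of the lattices
\[ \Lambda=\begin{pmatrix}e_1\Z&\Z\\ \ell\Z&e_2\Z\end{pmatrix},\qquad\Lambda^\vee=\begin{pmatrix}e_2^{-1}\Z&\ell^{-1}\Z\\ \Z&e_1^{-1}\Z\end{pmatrix}. \]
These are dual for the pairing $\tr(h'h^*)$, which is preserved up to sign by $h\mapsto x^{-1}hy$. Poisson summation gives
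\[ I(\varphi,\Lambda)=(\ell e_1e_2)^{-1}I(\hat\varphi,\Lambda^\vee). \]
We have $\hat\varphi\ll R$. On the support of $\hat\varphi$ the off-diagonal entries have size $\asymp\tau/\sqrt R$, and we may truncate the diagonal entries at $Z^2/\sqrt R$. In \eqref{unfold} we then have $|\det\delta|\asymp\tau^2/R$. Moreover $g=\sm abcd$ is confined to the set $|b|,|c|\asymp1$, $a,d\ll Z^2/\tau$, which has measure $\lle\tau^{-2}$. For such $g$,
\[ g\,\ma(\tau)\mw=\ma(1/\tau)\sm{-b}{\tau a}{-d/\tau}c,\qquad g\,\ma(1/\tau)=\ma(\tau)\mw\sm c{\tau d}{-a/\tau}{-b}. \]
Dropping the lower left entries again, we get
\[ g\Phi=(\ma(1/\tau)U_1')^{\alpha_1}(\ma(\tau)\mw U_2')^{\alpha_2}+O(Z^{O(1)}\tau^{-2}). \]
The Kirillov functions of $U_1',U_2'\in\mathcal V^c$ are supported in a fixed compact set, and their $j$-th derivatives are $\ll Z^{2j}$.

We now pair $U_1'$ with $U_4$ and $U_2'$ with $U_3$. Lemma \ref{horo} gives
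\[ \langle(g\Phi)^\delta,\Phi'\rangle\lle\eta(\mu_1)^{1/2}\eta(\mu_2)^{1/2},\qquad\mu_1=k_1\alpha_1\delta\alpha_2^*,\quad\mu_2=k_2\alpha_2\delta\alpha_1^*, \]
where $k_1=(e_1,\ell_2)(e_2,\ell_1)$ and $k_2=(e_1,\ell_1)(e_2,\ell_2)$. These scalars make $\mu_1,\mu_2$ integral, and they satisfy $k_i\mid\ell_0$ and $k_1k_2=e_1e_2$. We have $|\det\mu_i|\asymp R_i:=k_i^2\ell\tau^2/R$. The maps $\Gamma_0(\ell)\delta\mapsto\Gamma\mu_i$ have fibres of size at most $[\Gamma:\Gamma_0(\ell)]\lle\ell$. The Cauchy--Schwarz inequality and \eqref{eta} now give
\[ I(\varphi,\Lambda)\lle\frac R{\ell e_1e_2\tau^2}\cdot\ell(R_1R_2)^{1/2}\tau^\kappa\Bigl(1+\frac{\ell\ell_0^2\tau}R\Bigr)=\tau^\kappa\ell\Bigl(1+\frac{\ell\ell_0^2\tau}R\Bigr). \qedhere \]
\end{proof}

\subsection{The recursion}

\begin{lemma}\label{recursion}
The statement $\mathcal H(0)$ holds.
\end{lemma}

\begin{proof}
We show that $\mathcal H(\kappa)$ implies $\mathcal H(\kappa/(1+\kappa))$. This gives $\mathcal H(1/j)$ for every $j$, and hence the lemma.

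Let $k$ be an even bounded function supported in $[-1,1]$, with $\hat k\ge0$ everywhere and $\hat k\ge1$ on $[-1,1]$. Then
\[ \|\Pi_\tau v\|^2\le\frac1\tau\int k(t/\tau)\langle\mn(t)v,v\rangle\,dt . \]
Take $V\ge0$ and $R\ge\tau$. We apply this to $v=F^\delta\overline{F'}$ for every $\delta$ occurring in $T_r$ at level one. At least $r$ of these matrices lie in $\Gamma\ma(r)\Gamma$, so
\[ \sum_rV\Bigl(\frac rR\Bigr)\bigl\|\Pi_\tau\bigl(F^{\ma(r)}\overline{F'}\bigr)\bigr\|^2\le\frac1\tau\int k\Bigl(\frac t\tau\Bigr)\sum_r\frac{V(r/R)}r\sum_\delta\langle\mn(t)v,v\rangle\,dt . \]
The range $|t|\le1$ contributes $\lle R/\tau$. For $1\le|t|\le\tau$, Lemma \ref{horo} gives
\[ \langle\mn(t)v,v\rangle=\bigl\langle\Phi_{|t|}[F,\overline F]^\delta,\Phi_{|t|}[F',\overline{F'}]\bigr\rangle+O(1/|t|). \]
By the second bound of Lemma \ref{duality} with $\ell=1$, the sum over $r$ and $\delta$ is $\lle|t|^\kappa+R/|t|$. So the left side is $\lle\tau^\kappa+R/\tau$.

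The terms $r\le\tau$ of $E(R,\tau)$ contribute $\lle\tau^\kappa$ by $\mathcal H(\kappa)$. Summing dyadically, we find
\[ E(R,\tau)\lle\tau^\kappa+R/\tau\qquad\text{for all }R,\tau\ge1. \]
Finally, by monotonicity,
\[ E(R,\tau)\le E\bigl(R,\tau^{1/(1+\kappa)}\bigr)\lle\tau^{\kappa/(1+\kappa)}(1+R/\tau). \qedhere \]
\end{proof}

\subsection{Proof of Proposition \ref{triple}}
The Leibniz rule gives
\begin{equation}\label{leibniz}
\begin{aligned}
X\Phi_\tau[F,F']&=\tau\Phi_\tau[F,XF']-\tau^{-1}\Phi_\tau[YF,F'],\\
Y\Phi_\tau[F,F']&=-\tau\Phi_\tau[XF,F']+\tau^{-1}\Phi_\tau[F,YF'].
\end{aligned}
\end{equation}
So $X/\tau$, $Y/\tau$, $H$ and $\Omega/\tau^2$ map a function of type \eqref{class} to a bounded combination of such functions. Also $\Phi=-\tau^{-2}\Omega\Phi_\tau[X^{-1}F,X^{-1}F']+O(\tau^{-2})$. It follows that
\begin{equation}\label{support}
\begin{gathered}
\int(1+|t_\varpi|/\tau)^A\|\Phi_\varpi\|^2d\varpi\ll1,\\
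|\langle\Phi,1\rangle|^2+\int(1+|t_\varpi|)^{-4}\|\Phi_\varpi\|^2d\varpi\ll\tau^{-4}.
\end{gathered}
\end{equation}

Let $R_0=\ell\ell_0\tau^2$. Lemmas \ref{duality} and \ref{recursion} give $\mathcal Y(R)\lle\ell\ell_0$ for all $R\le R_0$: use the first bound for $R\le\ell\ell_0\tau$ and the second otherwise. With $V_0$ as in Section \ref{sec:first}, we deduce
\begin{equation}\label{longsum}
\sum_{(r,\ell)=1}V_0(r/R_0)\,r^{-1/2}\langle T_r\Phi,\Phi\rangle\lle\ell\ell_0 .
\end{equation}
On the other hand, Mellin inversion and a shift to $\Re s=-1$ give
\[ \sum_{(r,\ell)=1}\frac{\lambda_\varpi(r)}{\sqrt r}V_0\Bigl(\frac r{R_0}\Bigr)-L^{(\ell)}(1/2,\varpi)\lle\frac{(1+|t_\varpi|)^2}{\tau^2}+\frac{R_0^{1/2}}{(1+|t_\varpi|)^4}. \]
The last term accounts for poles in the Eisenstein case. The constant function contributes $\ll R_0|\langle\Phi,1\rangle|^2$ to \eqref{longsum}. By \eqref{support} we conclude that
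\[ \int L^{(\ell)}(1/2,\varpi)\|\Phi_\varpi\|^2d\varpi\lle\ell\ell_0 . \]
The Eisenstein values $|L^{(\ell)}(1/2-it,\chi)|^2$ are non-negative and can be dropped. \qed

\section{Proof of Proposition \ref{period}}\label{sec:prop}

By \eqref{leibniz},
\begin{equation}\label{derivative}
\Phi_\tau[F,F']=\Psi+\tau^{-2}\Phi_\tau[YF,X^{-1}F'],\qquad\Psi=\tau^{-1}X\Phi,\quad\Phi=\Phi_\tau[F,X^{-1}F'].
\end{equation}
The second term contributes $\lle d^{1/2}\tau^{-2}$ trivially. We split $\Psi$ into its cuspidal part and the orthogonal part $\Psi^\perp$.

For any function $W$ we have
\[ \int|u/\tau||W(u)|\dx u\ll\|W\|+\|(u/\tau)^2W\|, \]
with norms in $L^2(\R^\times,d^\times u)$. By \eqref{spectral} and \eqref{hecke}, the cuspidal part therefore contributes
\[ \lle\sum_\pi|\lambda_\pi(d)|L(1/2,\pi)\bigl(\|\Phi_\pi\|+\|(\tau^{-2}X^2\Phi)_\pi\|\bigr). \]
The terms with $|t_\pi|>\tau D^\varepsilon$ are negligible by \eqref{support}. To the rest we apply the Cauchy--Schwarz inequality, Proposition \ref{first} with $D^{1+3\varepsilon}$ in place of $D$, and Proposition \ref{triple}. This gives
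\[ \lle(\ell^{3/8}D^{7/8})^{1/2}(\ell\ell_0)^{1/2}=B(\ell)D^{7/16}. \]

For $\Psi^\perp$ we use the Fricke involution $\Psi'(x)=\Psi(\mw\ma(\ell)x\mw)$. It commutes with $T_d$ and with the cuspidal projection, and it maps $\Phi_\tau[F,F']$ to $\Phi_\tau[F',F]$. We have
\[ \mathcal L(T_d\Psi^\perp)=\int_{\ell^{-1/2}}^\infty\bigl(T_d\Psi^\perp+T_d\Psi'^\perp\bigr)(\ma(y))\dx y . \]
By Lemma \ref{crude}, the non-zero Fourier coefficients contribute $\lle\ell^{1/2}\tau\le B(\ell)D^{7/16}$. The constant terms are those of $T_d\Psi$ and $T_d\Psi'$. An $X$-derivative has constant term zero at $\ma(y)$. So \eqref{derivative} shows that $T_d$ maps any function of type \eqref{class} to one whose constant term is $\lle d^{1/2}\tau^{-2}(1+y/d)^{-1}$. These terms contribute $\lle d^{1/2}\tau^{-2}$. \qed

\section{A fourth moment on the projective line}

The remaining sections prove Theorem \ref{bilinear}. Let $\rho$ be the permutation representation of ${\rm SL}_2(\Z/q\Z)$ on $\ell^2(\mathbb P^1(\Z/q\Z))$. Let $\mathbf e_n$ be the function equal to $q^{-1/2}e(nx/q)$ at $[x:1]$ and to zero elsewhere. These vectors are orthonormal, and
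\begin{equation}\label{matrixcoeff}
\rho(\mn(h))\mathbf e_n=e(-hn/q)\mathbf e_n,\qquad\langle\rho(\mw)\mathbf e_m,\mathbf e_n\rangle=S(m,n;q)/q .
\end{equation}
For a unit $n$, the projection onto $\rho(g)^{-1}\mathbf e_n$ depends only on $n$ and the bottom row $v$ of $g$. We call it $P(v,n)$. It satisfies $P(tv,n)=P(v,\bar t^2n)$ for units $t$.

\begin{lemma}\label{fourth}
Let $f$ be a unit vector. For each $d\mid q$ there is a function $\Psi_d(v,n)\ge0$ of a primitive vector $v$ and a unit $n$ modulo $d$, such that $\Psi_d(tv,n)=\Psi_d(v,\bar t^2n)$ and
\begin{gather*}
\|P(v,n)f\|^2\le\sum_{d\mid q}\frac{\phi(d)}{\phi(q)}\Psi_d(v,n),\\
\sumstar_{n\bmod d}\Psi_d(v,n)\lle1,\qquad\sum_{v\in\mathbb P^1(\Z/d\Z)}\ \sumstar_{n\bmod d}\Psi_d(v,n)^2\lle\frac qd .
\end{gather*}
\end{lemma}

\begin{proof}
Suppose first that $q=p^s$. Let $\nu$ be a quadratic non-residue if $p$ is odd, and let $\nu=1$ if $p=2$. Put
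\[ \tilde P(v,n)=P(v,n)+P(v,\nu n)+\frac2{\phi(q)}\Bigl(1-\sumstar_{n'}P(v,n')\Bigr)\ge P(v,n). \]
For general $q$ the operator $P(v,n)$ is a tensor product of local projections, by the Chinese remainder theorem. We define $\tilde P(v,n)$ as the corresponding tensor product. Let
\[ \tilde A(v,\chi)=\sumstar_{n\bmod q}\chi(n)\tilde P(v,n),\qquad\Psi_d(v,n)=\frac1{\phi(d)}\Bigl|\sumstar_{\chi\bmod d}\bar\chi(n)\langle\tilde A(v,\chi)f,f\rangle\Bigr| . \]
The first inequality follows from Fourier inversion. The second follows from $\sum_n\tilde P(v,n)=2^{\omega(q)}$ and
\[ \sumstar_{\chi\bmod d}\chi(n)=\sum_{d'\mid(d,n-1)}\phi(d')\mu(d/d'). \]
It remains to show that $\tilde A(v,\chi)$ depends only on $v$ modulo the conductor $d$ of $\chi$, and that for every operator $B$
\begin{equation}\label{HS}
\sum_{v\in\mathbb P^1(\Z/d\Z)}\ \sumstar_{\chi\bmod d}|\tr(\tilde A(v,\chi)B)|^2\lle q\,\tr(BB^*).
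\end{equation}
Indeed, the third inequality follows from this by Parseval's identity, taking for $B$ the projection onto $f$. Both assertions pass to tensor products, since \eqref{HS} bounds the norm of a linear map between Hilbert spaces. So let $q=p^s$; we prove \eqref{HS} with an absolute constant.

For $d=1$ we have $\tilde A=2$, and both assertions are clear. For $d>1$ we have $\tilde A=(1+\bar\chi(\nu))A$, where $A(v,\chi)=\sum_n\chi(n)P(v,n)$. We may thus work with $A$, and for odd $p$ we may omit the quadratic character.

Let $\mathfrak g(\chi,h)=\sum_{n\bmod q}\chi(n)e(nh/q)$. Let $g,g'$ have bottom rows $v,v'$, and let $(c,t)$ be the bottom row of $g'g^{-1}$, so that $c=\pm\det(v,v')$. Suppose that $p\mid c$. After conjugation by $\rho(g)$, the operators $A(v,\chi)$ and $A(v',\chi)$ are supported on the affine points and have the kernels
\begin{equation}\label{kernels}
q^{-1}\mathfrak g(\chi,x-y)\qquad\text{and}\qquad q^{-1}\chi\bigl((cx+t)(cy+t)\bigr)\mathfrak g(\chi,x-y).
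\end{equation}
These agree if $v\equiv v'\pmod d$, which proves the first assertion.

For \eqref{HS} we must show that the Gram matrix with entries $\tr(A(v,\chi)A(v',\chi')^*)$ has norm $O(q)$. Its entries with $v=v'$ are $\phi(q)\delta_{\chi=\chi'}$.

Let $v\ne v'$ and $p\mid c$, so that $d\nmid c$. Rescaling $v'$, we may take $t=1$. By \eqref{kernels} the entry is
\[ q^{-2}\sum_h\mathfrak g(\chi,h)\overline{\mathfrak g(\chi',h)}\sum_y\bar\chi'\bigl(1+ch+c((2+ch)y+cy^2)\bigr). \]
For odd $p$ the map $y\mapsto(2+ch)y+cy^2$ permutes the residues, so the inner sum vanishes. For $p=2$ and $4\mid c$, half of this polynomial is a permutation, so the inner sum vanishes if $d\nmid2c$. When $p=2$ we can split $\mathbb P^1(\Z/d\Z)$ into $O(1)$ sets, in each of which distinct points have $4\mid c$ and $d\nmid2c$. On each set the Gram matrix is diagonal. This settles $p=2$.

Finally let $p$ be odd and $p\nmid c$. By \eqref{matrixcoeff} and the Bruhat decomposition,
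\[ \tr(P(v,n)P(v',n'))=q^{-2}|S(1,nn'\bar c^2;q)|^2 . \]
Hence the entry is $\phi(q)\delta_{\chi\chi'=1}\chi(c)^2K(\chi)$, where, on opening the Kloosterman sums,
\[ K(\chi)=q^{-2}\sum_n\chi(n)|S(1,n;q)|^2=q^{-2}\sum_u\chi(-u)\mathfrak g(\chi,u-1)^2 . \]
Evaluating the Gau{\ss} sums gives
\[ |K(\chi)|=\frac1d\Bigl|\sum_{h\bmod d}\chi(1+hq/d)\bar\chi(h)^2\Bigr| . \]
The character $\chi^2$ is primitive modulo $d$. If $d<q$, the first factor has period $d/p$, and so $K(\chi)=0$. If $d=q$, we have a Jacobi sum and $|K(\chi)|=q^{-1/2}$.

In the latter case the matrix $(\chi^2(\det(v,v')))_{v,v'}$ has norm at most $q^{1/2}$. To see this, expand $\chi^2$ in additive characters and extend the two test functions homogeneously to all primitive vectors. Then use that the matrix $e(\det(v,v')/q)$ on $(\Z/q\Z)^2$ has norm $q$. The entries with $p\nmid c$ therefore form a matrix of norm at most $\phi(q)$.
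\end{proof}

\section{Bilinear forms with almost prime support}

Let $(a,q)=1$. Throughout this section $\alpha$ is supported on integers in $[1,M]$ coprime to $q$, $\beta$ is supported in $[1,N]$, and
\[ \mathcal B(\alpha,\beta)=\frac1q\sum_{m,n}\alpha_m\beta_nS(am,n;q). \]
We first record the P\'olya--Vinogradov bound for a general modulus.

\begin{lemma}\label{PV}
If $M\le q$, then $\mathcal B(\alpha,\beta)\lle\|\alpha\|_2\|\beta\|_2\bigl((N/q)^{1/2}+M^{1/2}q^{-1/4}\bigr)$.
\end{lemma}

\begin{proof}
The Cauchy--Schwarz inequality and Poisson summation give
\[ |\mathcal B|^2\ll\frac{N\|\beta\|_2^2}{q^2}\sum_{m,m'}|\alpha_m\alpha_{m'}|\sum_{|h|\le q/N}\Bigl|\sum_{(x(1+hx),q)=1}e\Bigl(\frac{amx-am'x\,\overline{1+hx}}q\Bigr)\Bigr| . \]
For $h=0$ the inner sum is at most $(m-m',q)$. It suffices to show that it is always $\lle q^{1/2}(h,q)^{1/2}$.

After scaling $x$ by a unit we may assume that $h\mid q$. With $z=1+hx$, the phase is $a(mz+m'\bar z-m-m')/(qh)$. Remove the condition $(x,q)=1$ by M\"obius inversion, and detect the resulting congruence for $z$ by additive characters. We obtain averages of Kloosterman sums modulo $qh$ whose second argument is a unit, and Weil's bound completes the proof.
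\end{proof}

Call $\mathcal S\subseteq[1,M]$ \emph{rough} if $q^{3/8}\le M\le q^{5/8}$, the elements of $\mathcal S$ are coprime to $q$, and one of the following holds:
\begin{itemize}
\item $\mathcal S$ consists of primes;
\item $M=P_1P_2$ with $q^{1/8}\le P_1,P_2\le q^{1/4}$, and $\mathcal S$ consists of products $p_1p_2$ of primes $p_i\le P_i$.
\end{itemize}
The next lemma is inspired by Heath-Brown \cite{HB} and Banks and Shparlinski \cite{BS}, who consider all the integers of an interval.

\begin{lemma}\label{energy}
Let $\mathcal S$ be rough, $d\mid q$, and $C\subseteq(\Z/d\Z)^\times$ with $|C|\le dq^{-5/8}$. Then the congruence $cm\equiv c'm'\pmod d$ has $O(|C|M)$ solutions with $c,c'\in C$ and $m,m'\in\mathcal S$.
\end{lemma}

\begin{proof}
Let $k\le3$ and $q^{3/8}\le P^k\le q^{5/8}$. Then
\[ N_j=\frac1{\phi(d)}\sum_{\chi\bmod d}\Bigl|\sum_{c\in C}\chi(c)\Bigr|^2\Bigl|\sum_{p\le P,\ p\nmid q}\chi(p)\Bigr|^{2j} \]
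counts the solutions of $cp_1\cdots p_j\equiv c'p_1'\cdots p_j'$. Write $N_k=|C|Z^k$. H\"older's inequality gives $N_j\le|C|Z^j$ for $j\le k$.

For $j=k$, at most $k^2PN_{k-1}$ solutions have a prime occurring on both sides. A sublattice of $\Z^2$ of index $d$ contains $O(1+P^{2k}/d)$ coprime pairs in $[1,P^k]^2$. So the number of other solutions is
\[ \ll|C|^2(1+P^{2k}/d)\ll|C|P^k. \]
Thus $Z^k\ll PZ^{k-1}+P^k$, which gives $Z\ll P$.

For a set of primes we take $k=1$. In the second case we can take $k\in\{2,3\}$ for each $P_i$. Then $N_2\ll|C|P_i^2$, and the Cauchy--Schwarz inequality in $\chi$ completes the proof.
\end{proof}

\begin{prop}\label{typeII}
If $\alpha$ is supported on a rough set $\mathcal S\subseteq[1,M]$, then
\[ \mathcal B(\alpha,\beta)\lle M^{1/6}\|\alpha\|_3\|\beta\|_2\bigl(q^{-1/16}+(MN)^{1/2}q^{-5/8}\bigr). \]
\end{prop}

\begin{proof}
Put $H_1=q/M$ and $H_2=Mq^{-1/8}$, so that $H_1H_2=q^{7/8}$ and $q^{1/4}\le H_2\le q^{1/2}$. Let $f'=\sum_m\alpha_m\mathbf e_{am}$, and let $I$ be an interval of length $q/H_2$. We shall prove that
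\begin{equation}\label{goal}
\sum_{n\in I}|\langle\rho(\mw)f',\mathbf e_n\rangle|^2\lle q^{-1/8}\bigl(M^{1/2}\|\alpha\|_\infty\|\alpha\|_2^2\bigr)^{2/3}.
\end{equation}
This suffices: we can cover $[1,N]$ by $O(1+MNq^{-9/8})$ such intervals, and split $\alpha$ by the size of its entries into $O(\log q)$ pieces $\alpha'$ with $\|\alpha'\|_\infty\|\alpha'\|_2^2\ll\|\alpha\|_3^3$. By homogeneity we assume that $\|\alpha\|_\infty=M^{-1/2}$.

\emph{Step 1: words of length three.} Fix $n_0\in I$, let $H_i'=\lceil H_i/10\rceil$, and put
\[ A_1=\frac2{H_1'}\sum_{0\le h<H_1'}\rho(\mn(\bar ah)),\qquad A_2=\frac2{H_2'}\sum_{0\le h<H_2'}e\Bigl(\frac{hn_0}q\Bigr)\rho(\mn(h)). \]
The eigenvalues of $A_1$ on $\mathbf e_{am}$ for $m\le M$, and of $A_2$ on $\mathbf e_n$ for $n\in I$, have modulus at least $1$. So $f'=A_1f_0$ with $\|f_0\|\le\|\alpha\|_2$. With $\mathcal K=A_2\rho(\mw)A_1$, the left side of \eqref{goal} is at most
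\[ \|\mathcal Kf_0\|^2\le\|\mathcal K\mathcal K^*\mathcal Kf_0\|^{2/3}\|f_0\|^{4/3}, \]
by H\"older's inequality for the singular values. For a suitable unit vector $f$,
\[ \|\mathcal K\mathcal K^*\mathcal Kf_0\|\ll\frac1{H_1H_2^2}\sum_{\substack{|h_1|,|h_3|\le H_2\\|h_2|\le H_1}}|\langle\rho(g)f,f'\rangle|,\qquad g=\mw\,\mn(h_1)\mw\,\mn(\bar ah_2)\mw\,\mn(h_3). \]
We must show that this is $\lle q^{-3/16}$. The bottom row of $g$ is
\[ v=-(c,\ ch_3-h_1),\qquad c=\bar ah_1h_2-1 . \]

Each summand is at most $1$. The triples with $h_1h_2=0$ have proportion $\ll q^{-1/4}$. The other triples with $(c,q)>q^{3/16}$ have proportion $\lle q^{-3/16}$, by the divisor bound. We discard both kinds, and write $\mathbb E$ for the sum over the remaining triples divided by $H_1H_2^2=Mq^{3/4}$.

By Lemma \ref{fourth},
\[ |\langle\rho(g)f,f'\rangle|\le\sum_{d\mid q}\Bigl(\frac{\phi(d)}{\phi(q)}\Bigr)^{1/2}\Sigma_d(v,a),\qquad\Sigma_d(v,n)=M^{-1/2}\sum_{m\in\mathcal S}\Psi_d(v,mn)^{1/2}. \]
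It is therefore enough to prove, for each $d\mid q$, that
\begin{equation}\label{expect}
\mathbb E\,\Sigma_d(v,a)\lle K^{-1/2},\qquad K=dq^{-5/8}.
\end{equation}
We have $\Sigma_d(v,n)^2\le\sum_m\Psi_d(v,mn)\lle1+M/d$, which gives \eqref{expect} if $K<1$. From now on let $K\ge1$.

\emph{Step 2: large values.} Let $\delta\ge q^\varepsilon K^{-1/2}$ with $q$ large, and put
\[ C_v=\{n\in(\Z/d\Z)^\times:\Sigma_d(v,n)\ge\delta\}. \]
Take $C\subseteq C_v$ with $|C|\le K$. Let $r(x)$ be the number of representations $x\equiv mn\pmod d$ with $m\in\mathcal S$ and $n\in C$. Lemma \ref{energy} gives $\|r\|_2^2\ll|C|M$. By the Cauchy--Schwarz inequality,
\[ |C|\delta\le M^{-1/2}\|r\|_2\|\Psi_d(v,\cdot)\|_1^{1/2},\qquad|C|\delta^2\le\|r\|_2\|\Psi_d(v,\cdot)\|_2 . \]
The first inequality gives $|C|\lle\delta^{-2}$. This excludes $|C|=\lfloor K\rfloor$, so $|C_v|\le K$. We may thus take $C=C_v$ in the second, which gives
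\[ |C_v|\ll M\delta^{-4}\|\Psi_d(v,\cdot)\|_2^2 . \]
Now $\Sigma_d(tv,a)=\Sigma_d(v,\bar t^2a)$, and a unit has $\lle1$ square roots. Summing over $\mathbb P^1(\Z/d\Z)$ with Lemma \ref{fourth}, we obtain
\begin{equation}\label{levelset}
\#\{v\bmod d:\Sigma_d(v,a)\ge\delta\}\lle\frac{Mq}{d\,\delta^4}.
\end{equation}

\emph{Step 3: multiplicities.} The class of $v$ modulo $d$ determines $h_1h_2$ modulo $d$. Once $h_1,h_2$ are chosen, it determines $h_3$ modulo $d/(c,d)$. Since $d\ge q^{5/8}$, the number of triples with a given $v$ modulo $d$ is
\[ \lle(1+q^{7/8}/d)(1+q^{11/16}/d)\ll q/d . \]
Together with \eqref{levelset} this gives
\[ \mathbb E\,1_{\Sigma_d(v,a)\ge\delta}\lle\frac{q^{5/4}}{d^2\delta^4}=\frac1{K^2\delta^4}. \]
Integration over $\delta$ proves \eqref{expect}.
\end{proof}

\section{Proof of Theorem \ref{bilinear}}

We first use multiplicativity to remove the condition on the support.

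\begin{lemma}\label{factor}
Let $(a,q)=1$, $q\mid q_0$ and $M\le q^{5/8}$. Let $\alpha_m=\lambda_1(m)$ if $m\le M$ and $(m,q_0)=1$, and $\alpha_m=0$ otherwise. For $\beta$ supported in $[1,N]$ we have
\[ \mathcal B(\alpha,\beta)\lle M^{1/2}\|\beta\|_2\bigl(q^{-1/16}+(N/q)^{1/2}+(MN)^{1/2}q^{-5/8}\bigr). \]
\end{lemma}

\begin{proof}
Lemma \ref{PV} covers the terms $m\le q^{1/4}$. Let $P^+$ and $P^-$ denote the largest and smallest prime factor, with $P^+(1)=1$. Every $m>q^{1/4}$ factors uniquely as $m=m'u$ with
\[ m'/P^-(m')\le q^{1/4}<m',\qquad P^+(u)\le P^-(m'). \]
By the Hecke relation,
\[ \lambda_1(m)=\lambda_1(m')\lambda_1(u)-\lambda_1\bigl(m'/P^-(m')\bigr)\lambda_1\bigl(u/P^+(u)\bigr)1_{P^+(u)=P^-(m')}. \]

We restrict to $m'\asymp M'$, so that $u\ll M/M'$. The conditions linking $m'$ and $u$, including $m'u\le M$, are separated by Fourier integrals at the cost of a power of $\log q$. Since $S(am'u,n;q)=S(am',un;q)$, we can merge $u$ and $n$ into one variable. We obtain forms $\mathcal B(\alpha',\beta')$ of lengths $M'$ and $N'\ll MN/M'$. By \eqref{l4} and the divisor bound,
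\[ \|\alpha'\|_3\lle M'^{1/3},\qquad\|\beta'\|_2\lle(M/M')^{1/2}\|\beta\|_2 . \]

For $q^{1/4}<m'\le q^{3/8}$, Lemma \ref{PV} gives the claim. If $m'>q^{3/8}$, then $P^-(m')>q^{1/8}$, so $m'/P^-(m')$ has at most one prime factor. Hence $m'$ is a prime or a product of two primes in $(q^{1/8},q^{1/4}]$. After a dyadic subdivision these $m'$ form rough sets, and Proposition \ref{typeII} applies.
\end{proof}

Let $\mathcal T$ be the sum in Theorem \ref{bilinear}. By symmetry we may assume that $M\le N$.

Suppose first that $N\ge q^{7/8}$. Choose $F\in\mathcal V_2$ with $W_F(y)=\sqrt y\,V_2(y)$, and put $N^*=q^2/N\le q^{9/8}$. Opening the Kloosterman sum and using \eqref{voronoi}, we get
\[ \mathcal T=\sqrt N\sum_m\lambda_1(m)V_1\Bigl(\frac mM\Bigr)\sum_{n\ne0}\frac{\lambda_2(|n|)}{\sqrt{|n|}}W_{\mw F}\Bigl(\frac n{N^*}\Bigr)S(am-n,0;q). \]
The Ramanujan sum is at most $(am-n,q)$. By \eqref{Wdecay} and $\lambda_2(n)\ll n^{1/9}$,
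\[ \mathcal T\lle M\sqrt N\,(N^*)^{1/9-1/2}(q+N^*)\ll MNq^{1/4}. \]

Now let $N\le q^{7/8}$. If $M>q^{5/8}$, then \eqref{matrixcoeff} gives $\mathcal T\lle q\sqrt{MN}\le MNq^{3/8}$. So let $M\le q^{5/8}$.

Write $m=um'$ with $u\mid q^\infty$ and $(m',q)=1$. There are $\lle1$ values of $u$. Let $g=(u,q)$ and $q'=q/g$, and write $g=g_1g_2$ with $g_1\mid q'^\infty$ and $(g_2,q')=1$. By twisted multiplicativity,
\[ \frac{S(am,n;q)}q=1_{g_1\mid n}\,\frac{S(0,n;g_2)}{g_2}\cdot\frac{S(a'm',n/g_1;q')}{q'},\qquad a'=a\bar g_2\,u/g , \]
and $a'$ is a unit modulo $q'$. The factor in front of the last quotient has modulus at most $(n,g)/g$. We absorb it, together with $\lambda_2(n)V_2(n/N)$, into a sequence $\beta$ indexed by $n/g_1$. By \eqref{l4} and the Cauchy--Schwarz inequality, $\|\beta\|_2\lle N^{1/2}g^{-1/4}$.

Remove $V_1$ by partial summation. Since $M/u\le q'^{5/8}$, Lemma \ref{factor} applies with modulus $q'$ and $q_0=q$. The contribution of $u$ to $\mathcal T$ is therefore
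\[ \lle q\,|\lambda_1(u)|\Bigl(\frac{MN}u\Bigr)^{1/2}g^{1/4}\bigl(q^{-1/16}+(MN)^{1/2}q^{-5/8}\bigr). \]
As $|\lambda_1(u)|u^{-1/2}g^{1/4}\ll1$, this completes the proof. \qed

\begin{thebibliography}{BFKMM}

\bibitem[BS]{BS} W. Banks, I. Shparlinski, \emph{Congruences with intervals and arbitrary sets}, Arch. Math. \textbf{114} (2020).

\bibitem[BR]{BR} J. Bernstein, A. Reznikov, \emph{Subconvexity bounds for triple $L$-functions and representation theory}, Ann. of Math. \textbf{172} (2010).

\bibitem[BFKMM]{BFKMM} V. Blomer, \'E. Fouvry, E. Kowalski, Ph. Michel, D. Mili\'cevi\'c, \emph{On moments of twisted $L$-functions}, Amer. J. Math. \textbf{139} (2017).

\bibitem[BH1]{BH1} V. Blomer, G. Harcos, \emph{The spectral decomposition of shifted convolution sums}, Duke Math. J. \textbf{144} (2008).

\bibitem[BH2]{BH2} V. Blomer, G. Harcos, \emph{Twisted $L$-functions over number fields and Hilbert's eleventh problem}, Geom. Funct. Anal. \textbf{20} (2010).

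\bibitem[BK]{BK} V. Blomer, R. Khan, \emph{Twisted moments of $L$-functions and spectral reciprocity}, Duke Math. J. \textbf{168} (2019).

\bibitem[BM]{BM} V. Blomer, D. Mili\'cevi\'c, \emph{The second moment of twisted modular $L$-functions}, Geom. Funct. Anal. \textbf{25} (2015). We refer to the 2014 version, arXiv:1404.7845.

\bibitem[BP]{BP} V. Blomer, A. Pascadi, \emph{Bilinear forms with Kloosterman sums via quadratic characters}, arXiv:2607.24311.

\bibitem[CFKRS]{CFKRS} J. B. Conrey, D. Farmer, J. Keating, M. Rubinstein, N. Snaith, \emph{Integral moments of $L$-functions}, Proc. London Math. Soc. \textbf{91} (2005).

\bibitem[DI]{DI} J.-M. Deshouillers, H. Iwaniec, \emph{Kloosterman sums and Fourier coefficients of cusp forms}, Invent. Math. \textbf{70} (1982).

\bibitem[GeJ]{GJ} S. Gelbart, H. Jacquet, \emph{A relation between automorphic representations of ${\rm GL}(2)$ and ${\rm GL}(3)$}, Ann. Sci. \'Ecole Norm. Sup. \textbf{11} (1978).

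\bibitem[GoJ]{GoJ} R. Godement, H. Jacquet, \emph{Zeta functions of simple algebras}, Lecture Notes in Math. \textbf{260}, Springer, 1972.

\bibitem[Go]{Go} A. Good, \emph{The square mean of Dirichlet series associated with cusp forms}, Mathematika \textbf{29} (1982).

\bibitem[Gu]{Gu} J. Guo, \emph{On the positivity of the central critical values of automorphic $L$-functions for ${\rm GL}(2)$}, Duke Math. J. \textbf{83} (1996).

\bibitem[HB]{HB} D. R. Heath-Brown, \emph{The differences between consecutive smooth numbers}, Acta Arith. \textbf{184} (2018).

\bibitem[IK]{IK} H. Iwaniec, E. Kowalski, \emph{Analytic number theory}, AMS Colloquium Publications \textbf{53}, 2004.

\bibitem[Kh]{Kh} R. Khan, \emph{The fifth moment of Hecke $L$-functions in the weight aspect}, arXiv:1801.02212.

\bibitem[KS]{KS} H. Kim, \emph{Functoriality for the exterior square of ${\rm GL}_4$ and the symmetric fourth of ${\rm GL}_2$}, with Appendix 2 by H. Kim and P. Sarnak, J. Amer. Math. Soc. \textbf{16} (2003).

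\bibitem[KY]{KY} E. M. K{\i}ral, M. Young, \emph{The fifth moment of modular $L$-functions}, arXiv:1701.07507.

\bibitem[KMS]{KMS} E. Kowalski, Ph. Michel, W. Sawin, \emph{Bilinear forms with Kloosterman sums and applications}, Ann. of Math. \textbf{186} (2017).

\bibitem[MQW]{MQW} D. Mili\'cevi\'c, X. Qin, X. Wu, \emph{Bilinear forms with Kloosterman sums and moments of twisted $L$-functions}, arXiv:2511.07550.

\bibitem[Pa]{Pa} A. Pascadi, \emph{Non-abelian amplification and bilinear forms with Kloosterman sums}, arXiv:2511.08445.

\bibitem[Sh]{Sh} I. Shkredov, \emph{Modular hyperbolas and bilinear forms of Kloosterman sums}, J. Number Theory \textbf{220} (2021).

\bibitem[Y]{Y} M. Young, \emph{The fourth moment of Dirichlet $L$-functions}, Ann. of Math. \textbf{173} (2011).

\end{thebibliography}

\end{document}
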